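\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\QED}{\ \rule{.1in}{.1in}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\pf}{\noindent{\em Proof.} }
\begin{document}

\begin{center}
{\Large\bf Approximation schemes for sparsest cut and balanced cuts\\ in minor-free graphs}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a polynomial-time approximation scheme for uniform sparsest cut on every class of graphs that excludes a fixed minor. The best previous guarantee for $K_r$-minor-free graphs was a factor $O(\log r)$. We also give a bicriteria approximation scheme for minimum bisection on these classes, extending a theorem of Fox, Klein and Mozes for planar graphs. Both results follow from one algorithm, which approximates the cheapest cut of any prescribed weight with relative error $\epsilon$ in both cost and weight. The algorithm discretizes a fractional cut until a graph of bounded tree-width appears, and then uses a lifted linear program of the kind developed by Bienstock and Mu\~noz.
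\end{abstract}

\section{Introduction}

Many graph partitioning problems ask for a cheap cut whose sides have suitable weights. With small integer weights they can be solved by dynamic programming when the tree-width is bounded, and several of them can be solved or closely approximated on planar graphs by working with cycles in the dual. Neither tool is available for general graphs with an excluded minor, where the known algorithms lose a constant factor. In this paper we remove that loss. The starting point is the LP construction of Bienstock and Mu\~noz \cite{BM}, which we apply to a graph derived from a fractional solution instead of to the input graph.

\begin{Def}
An {\bf instance} $I$ consists of a graph $G=(V,E)$ with $n$ vertices, rational edge costs $c\ge0$ and rational vertex weights $\pi\ge0$. Its encoding length is $|I|$. For $S\subseteq V$, $\delta(S)$ is the set of edges with exactly one end in $S$. We write $\pi(S)$ and $c(\delta(S))$ for the corresponding sums.
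\end{Def}

The \emph{uniform sparsest cut} and \emph{edge expansion} problems are, respectively,
\begin{equation}\label{usc}
\min_S\ \frac{c(\delta(S))}{\pi(S)\,\pi(V\setminus S)}
\qquad\mbox{and}\qquad
\min_S\ \frac{c(\delta(S))}{\min\{\pi(S),\pi(V\setminus S)\}},
\end{equation}
over sets with a positive denominator. The classical case is $\pi\equiv1$. When $\pi$ is the weighted degree, the second problem computes the \emph{conductance}. \emph{Minimum bisection} minimizes $c(\delta(S))$ subject to $\pi(S)=\pi(V)/2$. Our main result treats all weights at once.

\begin{theorem}\label{main}
Fix $r$. There is a randomized algorithm that, given an instance on a $K_r$-minor-free graph and a rational $0<\epsilon<1$, returns a list of vertex sets with the following property. For every $S^*\subseteq V$, some set $S$ in the list satisfies
$$|\pi(S)-\pi(S^*)|\ \le\ \epsilon\,\pi(S^*)\qquad\mbox{and}\qquad c(\delta(S))\ \le\ (1+\epsilon)\,c(\delta(S^*)).$$
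The output is always correct. The expected running time is $f(r,\epsilon)\,|I|^{O(1)}$, where the exponent depends only on $r$.
\end{theorem}

The error in the weight is relative to $\pi(S^*)$, however small this is compared with $\pi(V)$. This is what the ratio objectives need.

\begin{cor}\label{ratio}
On every proper minor-closed class of graphs, uniform sparsest cut, edge expansion and conductance have efficient polynomial-time approximation schemes.
\end{cor}

\begin{cor}\label{balanced}
On every proper minor-closed class, the following can be found in expected time $f(\epsilon)|I|^{O(1)}$, for any given $b>0$.
\begin{itemize}
\item[(a)] A set of weight between $(1-\epsilon)b$ and $(1+\epsilon)b$ whose cut costs at most $1+\epsilon$ times the minimum over sets of weight exactly $b$, if there are such sets. For $b=\pi(V)/2$ this is a bicriteria scheme for minimum bisection.
\item[(b)] A set of weight at most $(1+\epsilon)b$ whose ratio $c(\delta(S))/\pi(S)$ is at most $1+\epsilon$ times the minimum over sets of weight in $(0,b]$, if there are such sets. This is a bicriteria scheme for small-set expansion.
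\end{itemize}
\end{cor}

These results rest on a statement about linear programs. For integer weights $w\ge0$ and an integer $1\le b\le w(V)$, consider the \emph{fixed-weight} problem
$$\mbox{(FW):}\qquad \min\{\,c(\delta(S))\ :\ S\subseteq V,\ w(S)=b\,\}.$$
Represent a set $S$ by the point $(\mathbf 1_S,\mathbf 1_{\delta(S)})$ of the polytope
$$B=\{(p,y)\in[0,1]^V\times[0,1]^E\ :\ |p_u-p_v|\le y_{uv}\ \mbox{ for all } uv\in E\}.$$

\begin{example}\label{trivial}
The relaxation $\min\{c^Ty:(p,y)\in B,\ w^Tp=b\}$ always has value $0$, attained by $p\equiv b/w(V)$ and $y=0$. Rounding this point with a random threshold $\theta$ gives the set $\{u:p_u>\theta\}$, which is $\emptyset$ or $V$. Its expected weight is $b$, but its weight is not concentrated.
\end{example}

We show that any point of this relaxation can either be cut off by a small lifted formulation or be rounded with concentrated weight.

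\begin{theorem}\label{lp}
Fix $r$, let $J\ge100$ be an integer and put $\gamma=1/J$. Consider an instance of FW on a $K_r$-minor-free graph and a rational point $(p,y)\in B$ with $w^Tp=b$ and $c^Ty\le\Gamma$. One can construct an extended formulation of a polytope $Q^+$ with these properties.
\begin{itemize}
\item[(a)] The formulation has encoding length at most $f(r,J)(|I|+b)^{O(1)}$, a bound that does not depend on $(p,y)$.
\item[(b)] $Q^+$ contains $(\mathbf 1_S,\mathbf 1_{\delta(S)})$ for every $S$ with $w(S)=b$.
\item[(c)] If $(p,y)\in Q^+$, one can sample a set $S$ with
$$\Ex\,c(\delta(S))\le(1+24\gamma)\Gamma\qquad\mbox{and}\qquad \Ex\,|w(S)-b|\le10\gamma b.$$
\end{itemize}
The construction and the sampling take expected time $f(r,J)$ times a polynomial in $|I|$, $b$ and the encoding length of $(p,y)$.
\end{theorem}

The construction in \cite{BM} has three ingredients. Continuous variables are discretized in a way that keeps the tree-width bounded. A dense constraint is split into a tree of partial sums. Finally, each bag of a tree-decomposition receives a probability distribution, and consistent distributions are glued into a global one. We use all three. Here the discretization groups together vertices that the fractional cut seldom separates. After a cheap deletion, the graph on these groups has bounded tree-width. Its bags tell us which vertices to fix, and the constraint $w(S)=b$ is enforced through partial sums.

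\subsubsection{Prior work}

For general graphs, uniform sparsest cut has an $O(\log n)$-approximation from multicommodity flow \cite{LR} and an $O(\sqrt{\log n})$-approximation from semidefinite programming \cite{ARV}. A recent preprint \cite{OA} shows that every constant factor is NP-hard. Combined with that result, Corollary \ref{ratio} says that, unless NP has efficient randomized algorithms, a minor-closed class admits an approximation scheme exactly when it is proper.

For $K_r$-minor-free graphs, Klein, Plotkin and Rao \cite{KPR} obtained a factor $O(r^3)$. Better decompositions reduced this to $O(r^2)$ \cite{FT}, $O(r)$ \cite{AGGNT} and $O(\log r)$ \cite{CF}. All of these round the flow relaxation, whose gap is $\Omega(\log r)$ already on expanders with fewer than $r$ vertices. With unit weights, exact algorithms for the problems in (\ref{usc}) are known for planar graphs \cite{PP}, bounded genus \cite{Pat} and bounded tree-width \cite{BBPP}. To our knowledge, no polynomial-time approximation scheme was known for general minor-closed classes.

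The closest earlier result is the bicriteria scheme of Fox, Klein and Mozes \cite{FKM} for planar bisection. It relies on planar duality, and its error in the weight is a fraction of $\pi(V)$. For small-set expansion in minor-free graphs, Bansal et al.\ \cite{Ban} give a bicriteria algorithm that loses a constant factor in the ratio.

Lifted formulations over tree-decompositions have been used for sparsest cut with general demands \cite{CKR,GTW,CMV}. That problem is APX-hard already at tree-width two \cite{GTW}, and on planar graphs it has a quasi-polynomial $(2+\epsilon)$-approximation \cite{CGKL}. Baker's method \cite{Bak} and its LP version \cite{MM} pay a small fraction of the cost of the whole graph, which can far exceed the cost of an optimal cut.

Several devices below are borrowed. Conditioning on a few variables to reduce correlations comes from \cite{BRS,GS,RT}. Measuring distances relative to the LP value of a vertex is familiar from work on small-set expansion, for instance \cite{Ban}. Alternating between rounding and cutting inside the ellipsoid method is due to Carr et al.\ \cite{CFLP}. Our random radius is a version of the logarithmic cutoff of potential theory.

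\subsubsection{Organization of the paper}

Section \ref{sec:fw} derives Theorem \ref{main} and its corollaries from Theorem \ref{lp}. Section \ref{sec:dec} shows how a fractional cut decomposes a minor-free graph. Section \ref{sec:lift} gives the lifted formulation and proves Theorem \ref{lp}. A standard separator lemma is proved in the Appendix.

\section{Cuts of prescribed weight}\label{sec:fw}

Throughout this section we assume Theorem \ref{lp}. We first solve FW approximately.

\begin{lemma}\label{fwalg}
Fix $r$. For $0<\epsilon<1$, there is an algorithm for FW on $K_r$-minor-free graphs with expected running time $f(r,\epsilon)(|I|+b)^{O(1)}$. If the instance is feasible, with optimal value $\mathrm{OPT}$, the algorithm returns a set $S$ with $|w(S)-b|\le\epsilon b$ and $c(\delta(S))\le(1+\epsilon)\mathrm{OPT}$.
\end{lemma}

\pf Let $J=\lceil100/\epsilon^2\rceil$, $\gamma=1/J$ and $t=\sqrt\gamma\le\epsilon/10$. We try $\Gamma=0$ and all values $\Gamma=(1+\gamma)^ic_{\min}\le2c(E)$ with $i\ge0$, where $c_{\min}$ is the least positive cost. One of these satisfies $\mathrm{OPT}\le\Gamma\le(1+\gamma)\mathrm{OPT}$.

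For a given $\Gamma$, let $\mathcal K$ be the set of points of $B$ that satisfy $w^Tp=b$ and $c^Ty\le\Gamma$ and lie in every polytope $Q^+$ that Theorem \ref{lp} can produce. By part (a) there are finitely many such polytopes, and $\mathcal K$ is defined by inequalities of encoding length $f(r,\epsilon)(|I|+b)^{O(1)}$. By part (b), $\mathcal K\neq\emptyset$ if $\Gamma\ge\mathrm{OPT}$.

The ellipsoid method finds a point of such a polytope, or shows it to be empty, in oracle-polynomial time given a separation oracle \cite[Theorem 6.4.1]{GLS}. We answer a query $(p,y)$ as follows. If it violates an inequality of $B$, or $w^Tp=b$, or $c^Ty\le\Gamma$, we return the violated inequality. Otherwise we construct $Q^+$ for this point and test membership by linear programming. If $(p,y)\notin Q^+$, a basic Farkas certificate gives a separating inequality whose length is polynomial in that of the formulation. If $(p,y)\in Q^+$, we halt.

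Until we halt, our answers are those of a correct separation oracle for $\mathcal K$. We also halt on any point of $\mathcal K$. So if $\Gamma\ge\mathrm{OPT}$, we reach a point to which Theorem \ref{lp}(c) applies.

Sample $S$ from this point. By Markov's inequality, $|w(S)-b|>10tb$ has probability at most $t$. Likewise, $c(\delta(S))>(1+3t)(1+24\gamma)\Gamma$ has probability at most $1/(1+3t)\le1-2t$. Since $t\le1/10$, we have $(1+3t)(1+24\gamma)\le1+7t$. Thus with probability at least $t$,
$$|w(S)-b|\le\epsilon b\qquad\mbox{and}\qquad c(\delta(S))\le(1+0.7\epsilon)\Gamma.$$
We resample until both hold. Over all $\Gamma$, we return the cheapest set obtained. Its cost is at most $(1+0.7\epsilon)(1+\gamma)\mathrm{OPT}\le(1+\epsilon)\mathrm{OPT}$. \QED

\medskip
\noindent{\em Proof of Theorem \ref{main}.} Put $\emptyset$ in the list. This handles the case $\pi(S^*)=0$. Let $\epsilon_0=\epsilon/2$ and $M=\lceil n^2/\epsilon_0\rceil$. For each vertex $v$ with $\pi(v)>0$, set $\mu=\epsilon_0\pi(v)/n$ and
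$$w_u=\lfloor\pi(u)/\mu\rfloor\ \mbox{ if }\pi(u)\le\pi(v),\qquad w_u=2M\ \mbox{ otherwise}.$$
Run Lemma \ref{fwalg} with tolerance $\epsilon_0$ for each $b=1,\ldots,\min\{M,w(V)\}$, and add the outputs to the list.

Given $S^*$ of positive weight, let $v$ be its heaviest vertex and let $b=w(S^*)$. Then $1\le b\le M$. The corresponding output $S$ has $c(\delta(S))\le(1+\epsilon_0)c(\delta(S^*))$. Also $w(S)<2M$, so $S$ has no vertex heavier than $v$. For $T=S$ and for $T=S^*$ we therefore have
$$0\le\pi(T)-\mu\,w(T)\le n\mu\le\epsilon_0\pi(S^*).$$
Hence $|\pi(S)-\pi(S^*)|\le\epsilon_0\mu b+\epsilon_0\pi(S^*)\le\epsilon\pi(S^*)$. \QED

\medskip
\noindent{\em Proof of Corollaries \ref{ratio} and \ref{balanced}.} A proper minor-closed class excludes some $K_r$. For either problem in (\ref{usc}), take an optimal $S^*$ with $\pi(S^*)\le\pi(V)/2$, and let $S$ be as in Theorem \ref{main}. Then $\pi(S)\ge(1-\epsilon)\pi(S^*)$ and $\pi(V\setminus S)\ge(1-\epsilon)\pi(V\setminus S^*)$. So the best set in the list is within a factor $(1+\epsilon)/(1-\epsilon)^2$ of the optimum. For Corollary \ref{balanced}, take the best set in the list that meets the stated weight bounds. The loss is $1+\epsilon$ in (a) and $(1+\epsilon)/(1-\epsilon)$ in (b). In each case we finish by rescaling $\epsilon$. \QED

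\subsubsection{Can the weight tolerance be dropped?}

For general weights it cannot, unless NP has efficient randomized algorithms: deciding whether any set has weight $\pi(V)/2$ is the partition problem. For unit weights and exact balance, the $O(\log n)$-approximation of R\"acke \cite{Rac} applies, and we do not improve on it. The tolerance plays no role in the statement of Corollary \ref{ratio}. We have not optimized the running time, which for fixed $r$ is doubly exponential in $1/\epsilon^2$.

\section{Fractional cuts in minor-free graphs}\label{sec:dec}

We use two published results on minor-free graphs.

\begin{theorem}[\cite{KPR}; see also \cite{TV}]\label{kpr}
For every $r$ there are an integer $\beta$ and a polynomial-time algorithm with the following property. Given a $K_r$-minor-free graph $G$, edge costs $\hat c\ge0$, edge lengths $\ell\ge0$ and $\Delta>0$, it finds an edge set $F$ with $\hat c(F)\le(\beta/\Delta)\sum_e\hat c_e\ell_e$ such that any two vertices in the same component of $G-F$ are at distance at most $\Delta$ in $G$.
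\end{theorem}

\begin{theorem}[\cite{DHK}; see also \cite{DeV}]\label{dhk}
For every $r$ there is an integer $\alpha$ such that, for every $a\ge1$, the edges of a $K_r$-minor-free graph can be partitioned in polynomial time into $a+1$ classes, so that deleting any one class leaves tree-width at most $\alpha a$.
\end{theorem}

A graph of tree-width less than $k$ has a tree-decomposition with bags of size at most $k$ that can be found in time $f(k)n$ \cite{Bod}. We also need the following standard fact, proved in the Appendix.

\begin{lemma}\label{sep}
Suppose a graph has nonnegative vertex weights with total $W$, and a given tree-decomposition with bags of size at most $k$. For every $\tau>0$, one can find in polynomial time a set of at most $kW/\tau$ vertices whose deletion leaves components of weight at most $\tau$.
\end{lemma}

From now on fix $J$, $\gamma$, $\Gamma$ and $(p,y)$ as in Theorem \ref{lp}. A vertex with small $p_u$ is rarely in the set, so we measure its distances on a correspondingly small scale.

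\begin{Def}
The {\bf height} of a vertex $u$ is $h_u=p_u+b/w(V)$. For an edge $e=uv$, let
$$h_e=\min\{h_u,h_v\},\qquad \ell_e=y_e/h_e,\qquad \hat c_e=c_eh_e.$$
We write $\rho$ for the shortest-path distance in $G$ with lengths $\ell$.
\end{Def}

Directly from the definition,
\begin{equation}\label{basic}
h_u>0,\qquad h_u\ge p_u,\qquad |h_u-h_v|\le y_{uv},\qquad w^Th=2b,\qquad \sum_e\hat c_e\ell_e\le\Gamma .
\end{equation}

\begin{lemma}\label{lengths}
Let $u,z\in V$.
\begin{itemize}
\item[(a)] $h_z\le3^{\rho(u,z)}h_u$.
\item[(b)] If $\rho(u,z)\le1/2$, there is a path from $u$ to $z$ whose total $y$-value is at most $2\rho(u,z)h_u$.
\end{itemize}
\end{lemma}

\pf Along an edge $e$, the height grows by a factor of at most $1+\ell_e\le3^{\ell_e}$. This gives (a). For (b), take a shortest path for $\ell$ and let $Y$ be its total $y$-value. Every vertex on it has height at most $h_u+Y$. Thus $Y=\sum\ell_eh_e\le\rho(u,z)(h_u+Y)$, and (b) follows. \QED

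\medskip
The following constants depend only on $r$ and $J$:
$$\eta=2^{-J}\gamma,\qquad a=\beta J/\eta,\qquad k=\alpha a+1,\qquad K=2kJ\,3^{\beta J},\qquad N=kKJ^2 .$$

\begin{lemma}\label{structure}
One can compute an edge set $F$, a partition $P_0,\ldots,P_m$ of $V$ with $m\le n$ (where $P_0$ may be empty), and sets $Z_j\subseteq P_j$ as follows. Write $\rho_j(u)=\min_{z\in Z_j}\rho(u,z)$, with $\rho_j\equiv\infty$ if $Z_j=\emptyset$.
\begin{itemize}
\item[(i)] $\hat c(F)\le2\gamma\Gamma$.
\item[(ii)] $\sum_{z\in Z_0}p_z\le\gamma$, and $\rho_0(u)\le\eta$ for every $u\in P_0$.
\item[(iii)] Every edge of $G-F$ that joins two different sets $P_j$ has an end in $P_0$.
\item[(iv)] For $j\ge1$ we have $|Z_j|\le N$. Moreover, every component of the subgraph of $G-F$ induced by $\{u\in P_j:\rho_j(u)>\eta\}$ has $w$-weight at most $\gamma^2b$.
\end{itemize}
\end{lemma}

\pf We proceed in four steps.

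\medskip\noindent{\bf Step 1.} Apply Theorem \ref{kpr} to $G$, $\hat c$ and $\ell$ twice. With $\Delta=\beta J$ we get $F_1$, and with $\Delta=\eta$ we get $F_2$. By (\ref{basic}),
$$\hat c(F_1)\le\gamma\Gamma,\qquad \hat c(F_2)\le\beta\Gamma/\eta .$$
Call the components of $G-F_1-F_2$ \emph{cells}. Each cell has $\rho$-diameter at most $\eta$. Choose one vertex in each cell as its \emph{representative}, and give each cell the total $w$-weight of its vertices.

\medskip\noindent{\bf Step 2.} Let $H$ be the graph on the cells in which two cells are adjacent if an edge of $G-F_1$ joins them. Every such edge lies in $F_2$. Since cells are connected, $H$ is a minor of $G$. Apply Theorem \ref{dhk} to $H$ with parameter $a$. Choose the class whose underlying edges in $G-F_1$ have the least total $\hat c$-cost, and call this set of edges $F_3$. Then $\hat c(F_3)\le\beta\Gamma/(\eta a)=\gamma\Gamma$, so $F=F_1\cup F_3$ satisfies (i).

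Let $H'$ be $H$ without the chosen class. It has a tree-decomposition with bags of size at most $k$. Every edge of $G-F$ lies inside a cell or joins two cells that are adjacent in $H'$.

\medskip\noindent{\bf Step 3.} Apply Lemma \ref{sep} with $\tau=Kb$ to each component $C$ of $H'$. Let $P_0$ be the union of all deleted cells, and let $Z_0$ be the set of their representatives. Let $P_1,\ldots,P_m$ be the vertex sets in $G$ of the components of $H'$ that remain. Then $w(P_j)\le Kb$ for $j\ge1$. Property (iii) and the second part of (ii) are clear.

View $C$ as a set of vertices of $G$. It lies in one component of $G-F_1$. By Lemma \ref{lengths}(a), heights in $C$ differ by a factor of at most $3^{\beta J}$. Therefore
$$\sum_{z\in Z_0\cap C}h_z\ \le\ \frac{k\,w(C)}{Kb}\;3^{\beta J}\min_{u\in C}h_u\ \le\ \frac{k\,3^{\beta J}}{Kb}\sum_{u\in C}w_uh_u .$$
Summing over $C$ and using $w^Th=2b$ gives $\sum_{z\in Z_0}h_z\le\gamma$. This proves (ii).

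\medskip\noindent{\bf Step 4.} For each $j\ge1$, apply Lemma \ref{sep} with $\tau=\gamma^2b$ to the subgraph of $H'$ on the cells of $P_j$. It deletes at most $kKb/(\gamma^2b)=N$ cells. Let $Z_j$ be the set of their representatives. A vertex of $P_j$ with $\rho_j(u)>\eta$ lies in no deleted cell, so (iv) holds. \QED

\section{The lifted formulation}\label{sec:lift}

Fix the objects given by Lemma \ref{structure}. The sets $Z_1,\ldots,Z_m$ are small, so the formulation can list all $0/1$ patterns on each of them. The set $Z_0$ may be large. However, by (ii) the fractional solution rarely meets it, and one disjunction will suffice.

We first describe the sets $S$ that avoid $Z_0$. The equation $w(S)=b$ involves all of $P_0,\ldots,P_m$. As in the vertex splitting of \cite{BM}, we replace it by a chain of partial sums.

\begin{Def}
A {\bf state} for $P_j$ is a triple $\omega=(s,s',\sigma)$, where $0\le s\le s'\le b$ are integers and $\sigma\in\{0,1\}^{Z_j}$. For $j=0$ we require $s=0$ and $\sigma=0$. For $j=m$ we require $s'=b$.
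\end{Def}

For each $j$ and each state $\omega$ for $P_j$, introduce a variable $\lambda^j_\omega\ge0$ and a vector $(p^{j,\omega},y^{j,\omega})\in\mathbb R^V\times\mathbb R^E$. Let $Q$ be the set of points $(p',y')$ for which these can be chosen to satisfy, for all $j$ and $\omega=(s,s',\sigma)$,
\begin{subequations}\label{LP}
\begin{align}
&(p^{j,\omega},y^{j,\omega})\in\lambda^j_\omega B,\label{lpa}\\
&p^{j,\omega}_z=0\quad(z\in Z_0),\qquad p^{j,\omega}_z=\lambda^j_\omega\sigma_z\quad(z\in Z_j),\label{lpb}\\
&\textstyle\sum_{u\in P_j}w_u\,p^{j,\omega}_u=\lambda^j_\omega\,(s'-s),\label{lpc}\\
&\textstyle\sum_\omega\lambda^j_\omega=1,\qquad \sum_\omega(p^{j,\omega},y^{j,\omega})=(p',y'),\label{lpd}\\
&\textstyle\sum_{\omega:\,s'=i}\lambda^{j-1}_\omega=\sum_{\omega:\,s=i}\lambda^{j}_\omega\qquad(j\ge1,\ 0\le i\le b).\label{lpe}
\end{align}
\end{subequations}
Constraint (\ref{lpa}) stands for the inequalities of $B$ with their constant terms multiplied by $\lambda^j_\omega$, so the system is linear. The $\lambda$ variables with (\ref{lpe}) form the bag formulation of \cite{BM} for a path. The difference is that every state carries its own fractional cut of the whole graph. Note that $Q\subseteq B$.

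Finally, let
$$Q^+=\mathrm{conv}(Q\cup B_1),\qquad\mbox{where}\quad B_1=\Big\{(p'',y'')\in B:\ \sum_{z\in Z_0}p''_z\ge1\Big\}.$$

\subsection{Proof of Theorem \ref{lp}}

Each $P_j$ has at most $(b+1)^22^N$ states. The convex hull of a union of two polytopes has an extended formulation of size linear in their descriptions \cite{Bal}. This proves (a).

For (b), let $w(S)=b$. If $S$ meets $Z_0$, its point lies in $B_1$. Otherwise, for each $j$ take the state with
$$s=w\big(S\cap(P_0\cup\cdots\cup P_{j-1})\big),\qquad s'=s+w(S\cap P_j),\qquad \sigma=\mathbf 1_S|_{Z_j}.$$
Give it $\lambda^j_\omega=1$ and the vector $(\mathbf 1_S,\mathbf 1_{\delta(S)})$, and set all other variables to zero. This satisfies (\ref{LP}).

It remains to prove (c). Suppose $(p,y)\in Q^+$, and write it as a convex combination of a point $(p',y')\in Q$ and a point of $B_1$. By Lemma \ref{structure}(ii), the coefficient of the second point is at most $\gamma$. With $\kappa=1/(1-\gamma)$, we get
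\begin{equation}\label{dominate}
p'\le\kappa p\le\kappa h,\qquad y'\le\kappa y .
\end{equation}
Fix a solution of (\ref{LP}) for $(p',y')$. We round it in three steps.

\medskip\noindent{\bf Step 1: states.} Draw $\omega_0$ from $\lambda^0$. For $j=1,\ldots,m$, draw $\omega_j$ from $\lambda^j$, conditioned on its entry $s$ being equal to the entry $s'$ of $\omega_{j-1}$. By (\ref{lpe}) and induction, this is well defined and $\omega_j$ has distribution $\lambda^j$. Put
$$(\tilde p^j,\tilde y^j)=(p^{j,\omega_j},y^{j,\omega_j})/\lambda^j_{\omega_j}\ \in B,\qquad\qquad x_u=\tilde p^j_u\quad\mbox{for }u\in P_j .$$
By (\ref{lpd}), $\Ex(\tilde p^j,\tilde y^j)=(p',y')$ for every $j$. By (\ref{lpc}) the partial sums telescope, so in every outcome
\begin{equation}\label{total}
\sum_uw_ux_u=b .
\end{equation}

\noindent{\bf Step 2: radius.} Independently, choose $i$ uniformly in $\{1,\ldots,J\}$, and then $R$ uniformly in $[2^{-i}\gamma,\,2^{1-i}\gamma]$. Then $\eta\le R\le\gamma$, and the density of $R$ at a point $t$ is at most $2\gamma/t$. Partition $V$ into the following \emph{parts}:
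\begin{itemize}
\item the set $A_0=\{u\in V:\rho_0(u)\le R\}$, which contains $P_0$;
\item for each $j\ge1$, the set $A_j=\{u\in P_j\setminus A_0:\rho_j(u)\le R\}$;
\item for each $j\ge1$, the components of the subgraph of $G-F$ induced by $P_j\setminus(A_0\cup A_j)$. We call these parts \emph{light}.
\end{itemize}
By Lemma \ref{structure}(iv), a light part has weight at most $\gamma^2b$.

\medskip\noindent{\bf Step 3: thresholds.} No vertex of $A_0$ is put in $S$. Every other part draws its own independent uniform threshold $\theta\in[0,1]$, and contributes to $S$ its vertices with $x_u>\theta$.

\medskip
Each random choice has polynomially many distinguishable outcomes in terms of the size of (\ref{LP}), with rational probabilities. So the sampling meets the stated time bound.

Independent thresholds make the weight concentrate, but they may cut edges between different parts. The next lemma shows that $x$ is almost integral near the sets $Z_j$, which makes such edges cheap there. The lemma after it shows that spreading $R$ over $J$ scales saves a further factor of order $J$.

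\begin{lemma}\label{residual}
\begin{itemize}
\item[(a)] If $\rho_0(u)\le\gamma$, then $p'_u\le2\kappa\,\rho_0(u)h_u$.
\item[(b)] If $j\ge1$, $u\in P_j$ and $\rho_j(u)\le\gamma$, then $\Ex\,[x_u(1-x_u)]\le2\kappa\,\rho_j(u)h_u$.
\end{itemize}
\end{lemma}

\pf Take $j=0$ in (a). In either case, let $z\in Z_j$ be nearest to $u$. By Lemma \ref{lengths}(b) and (\ref{dominate}), there is a path $\Pi$ from $u$ to $z$ with $y'(\Pi)\le2\kappa\rho_j(u)h_u$.

In (a), $p'_z=0$ by (\ref{lpb}), and $(p',y')\in B$. Hence $p'_u\le y'(\Pi)$. In (b), $\tilde p^j_z\in\{0,1\}$ by (\ref{lpb}). Hence
$$x_u(1-x_u)\le|\tilde p^j_u-\tilde p^j_z|\le\tilde y^j(\Pi),$$
and we take expectations. \QED

\begin{lemma}\label{cutoff}
Let $e=uv$ be an edge and let $j\ge0$ satisfy $\rho_j(u)<\rho_j(v)$. Then
$$2\rho_j(u)\,h_u\cdot\Pr\big[\rho_j(u)\le R<\rho_j(v)\big]\ \le\ 6\gamma\,y_e .$$
\end{lemma}

\pf Write $d=\rho_j(u)$. We may assume $0<d\le\gamma$, since otherwise the left side is zero. The interval $[d,\rho_j(v))$ has length at most $\ell_e$, so the probability is at most $\min\{1,\,2\gamma\ell_e/d\}$. Also $h_u\le h_e+y_e$. The left side is therefore at most
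$$2d\,h_e\cdot\frac{2\gamma\ell_e}{d}+2d\,y_e\ \le\ 4\gamma y_e+2\gamma y_e .\QED$$

\medskip\noindent{\bf The cost.} Fix $R$ and an edge $e=uv$. We bound $\Pr[e\in\delta(S)\mid R]$ in five cases. By Lemma \ref{structure}(iii), an edge outside $F$ with no end in $A_0$ has both ends in one set $P_j$. So the cases are exhaustive, up to exchanging $u$ and $v$.

\begin{enumerate}
\item \emph{$e\in F$.} The probability is at most $p'_u+p'_v$. This equals $|p'_u-p'_v|+2\min\{p'_u,p'_v\}$, which is at most $y'_e+2\kappa h_e$.

\item \emph{$e\notin F$ and $u,v\in A_0$.} The probability is zero.

\item \emph{$e\notin F$, and $u,v$ lie in the same part within $P_j$, other than $A_0$.} The probability is $\Ex|x_u-x_v|\le\Ex\,\tilde y^j_e=y'_e$.

\item \emph{$e\notin F$, $u\in A_0$ and $v\notin A_0$.} Then $\rho_0(u)\le R<\rho_0(v)$. By Lemma \ref{residual}(a), the probability is
$$p'_v\ \le\ y'_e+p'_u\ \le\ y'_e+2\kappa\rho_0(u)h_u .$$

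\item \emph{$e\notin F$, $u\in A_j$ for some $j\ge1$, and $v$ lies in a light part of $P_j$.} Then $\rho_j(u)\le R<\rho_j(v)$, and the two thresholds are independent. Given the states, the edge is cut with probability
$$x_u+x_v-2x_ux_v\ =\ (x_v-x_u)(1-2x_u)+2x_u(1-x_u)\ \le\ \tilde y^j_e+2x_u(1-x_u).$$
By Lemma \ref{residual}(b), the expectation is at most $y'_e+4\kappa\rho_j(u)h_u$.
\end{enumerate}

Now average over $R$. By Lemma \ref{cutoff}, the excess over $y'_e$ contributes at most $6\kappa\gamma y_e$ in case 4 and at most $12\kappa\gamma y_e$ in case 5. Using (\ref{dominate}) and Lemma \ref{structure}(i),
$$\Ex\,c(\delta(S))\ \le\ \kappa\,c^Ty+2\kappa\,\hat c(F)+18\kappa\gamma\,c^Ty\ \le\ \kappa(1+22\gamma)\Gamma\ \le\ (1+24\gamma)\Gamma .$$

\medskip\noindent{\bf The weight.} Fix $R$ again. By (\ref{total}),
$$w(S)-b=\sum_uw_u\big(\mathbf 1_S(u)-x_u\big).$$
For $u\in A_0$, Lemma \ref{residual}(a) gives $\Ex|\mathbf 1_S(u)-x_u|=p'_u\le2\kappa\gamma h_u$. For $u\in A_j$ with $j\ge1$, Lemma \ref{residual}(b) gives $\Ex|\mathbf 1_S(u)-x_u|=2\,\Ex[x_u(1-x_u)]\le4\kappa\gamma h_u$. Since $w^Th=2b$, these vertices contribute at most $8\kappa\gamma b$ to $\Ex|w(S)-b|$.

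For the remaining vertices, condition also on the states. The variables $w(S\cap L)$, for the light parts $L$, are then independent. Each has mean $\sum_{u\in L}w_ux_u$ and takes values in $[0,\gamma^2b]$, so its variance is at most $\gamma^2b$ times its mean. By (\ref{total}), the variances sum to at most $\gamma^2b^2$. The light parts therefore contribute at most $\gamma b$. In total,
$$\Ex|w(S)-b|\ \le\ (8\kappa+1)\gamma b\ \le\ 10\gamma b .$$
This proves (c) and completes the proof of Theorem \ref{lp}. \QED

\appendix
\section{Proof of Lemma \ref{sep}}

Root the tree-decomposition. Declare all vertices \emph{active} and set $X=\emptyset$. While the active vertices have total weight more than $\tau$, do the following. Choose a deepest node $t$ such that the active vertices occurring in the bags of the subtree rooted at $t$ have weight more than $\tau$. Add the active vertices of the bag of $t$ to $X$, and deactivate all vertices occurring in that subtree.

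Each round deactivates weight more than $\tau$ and adds at most $k$ vertices to $X$. Hence $|X|\le kW/\tau$.

A vertex that is deactivated in this round but not added to $X$ occurs only in the subtree of a single child of $t$. Group such vertices by that child. By the choice of $t$, each group has weight at most $\tau$. At the start of the round, every active neighbor of a group lies in the same group or in the bag of $t$. Thus every component left after deleting $X$ lies within one group, or within the set of vertices that are still active at the end. In both cases its weight is at most $\tau$. \QED

\end{document}
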